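\documentclass[11pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{mainremark}{Remark}
\newcommand{\QQ}{\mathbb{Q}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\bA}{\mathbb{A}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SL}{\mathrm{SL}}
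\newcommand{\GL}{\mathrm{GL}}\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\bs}{\backslash}
\newcommand{\thK}{\theta^{\mathrm{Kudla}}}

\title{The Geometric Unitary Kudla Conjecture\\ for Zero-Cycles in Signature $(p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract:}
We consider unitary Shimura varieties over an arbitrary CM field, for Hermitian
spaces of arbitrary signature $(p,q)$ at one infinite place that are positive
definite at the others. We prove that the special zero-cycles of nonsingular index
are Fourier coefficients of a Hermitian Hilbert modular form of weight $p+q$ with
values in the Chow group. This was previously known for $q=1$. For $q\ge2$ we show,
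more precisely, that all these cycles are multiples of one canonical class. Over
abelian CM fields we obtain the full Kudla Conjecture in signature $(1,q)$, which
completes the case of real rank one for such fields.

\smallskip\noindent
\textsf{\textbf{Kudla Conjecture $\cdot$ Unitary Shimura varieties $\cdot$
Zero-cycles $\cdot$ Incoherent Hermitian spaces}}\\
\textsf{\textbf{MSC Primary: 14C25 $\cdot$ MSC Secondary: 11F27, 11F55, 11G18}}
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Kudla and Millson~\cite{KM} showed that cohomology classes of special cycles on
unitary Shimura varieties of signature $(p,q)$ are Fourier coefficients of Hermitian
modular forms. The Kudla Conjecture, which goes back to~\cite{K97a}, predicts the
same for their classes in the Chow group. In signature $(p,1)$ it is a theorem.
Liu~\cite{Liu} treated divisors and, following Zhang~\cite{Zhang}, reduced higher
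codimension to a question of convergence. Raum~\cite{Raum} recently settled that
question over all CM fields, after work of Bruinier--Raum~\cite{BR} in the orthogonal
case and of Xia~\cite{Xia} over five imaginary quadratic fields.

All these proofs start from relations among special divisors. For $q\ge2$ the first
generating series already consists of cycles of codimension $q$, and Zhang's
induction has no base. Kudla~\cite{K21} discusses the same lack of relations for
spaces with several indefinite places. His results there, and those of
Maeda~\cite{Maeda}, assume the Beilinson--Bloch Conjecture. We refer to~\cite{GT} for
the conjecture in signature $(p,q)$, and to~\cite{Du} for recent progress on the
related problem for Heegner cycles on Kuga--Sato varieties. To our knowledge, the
present paper gives the first unconditional results for $q\ge2$.

Let $E/F$ be a CM extension, and fix an embedding $E\subset\CC$ above a real place
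$v_1$ of $F$. Let $V$ be a Hermitian space over $E$ of signature $(p,q)$ at $v_1$,
with $p,q\ge1$, that is positive definite at the other infinite places. Let $D$ be
the space of negative $q$-planes in $V\otimes_E\CC$. For a neat congruence subgroup
$\Gamma\subset\U(V)(F)$, the variety $X=\Gamma\bs D$ has dimension $pq$, and it is
projective if $F\ne\QQ$. It carries a tautological bundle $\cN$ of rank $q$. We put
\[
 c=c_q(\cN^\vee),\qquad \lambda=c_1(\cN).
\]
Chow groups have rational coefficients unless a subscript says otherwise.

For $x\in V^g$ write $T(x)=(\langle x_i,x_j\rangle)$. If $x$ spans a totally positive
definite space of dimension $r$, the planes orthogonal to $x$ map onto a subvariety
of $X$ of codimension $rq$, and we let $Z(x)$ be its product with $c^{g-r}$. For all
other $x$ we set $Z(x)=0$. Given a $\Gamma$-invariant Schwartz function $\varphi$ on
$V(\bA_f)^g$, the Kudla generating series is
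\[
 \thK(\tau,\varphi)=\sum_t Z(t,\varphi)\,e(t\tau),\qquad
 Z(t,\varphi)=\sum_{\substack{x\in\Gamma\bs V^g\\ T(x)=t}}\varphi(x)Z(x)
 \in\CH^{gq}(X)_\CC ,
\]
where $e(t\tau)=\exp(2\pi i\tr_{F/\QQ}\tr(t\tau))$. The conjecture says that it is a
finite sum of Chow classes times Hermitian Hilbert modular forms of weight $p+q$,
and that it transforms by the Weil representation on $\varphi$. The series vanishes
for $g>p$. For $g=p$ its coefficients are zero-cycles, and this is the case that we
address.

\begin{maintheorem}[Modularity of special zero-cycles]\label{thm:A}
Let $g=p$, and let $q$ and $E/F$ be arbitrary. There is a Hermitian Hilbert modular
form of weight $p+q$ for the Weil representation, with values in $\CH_0(X)_\CC$,
whose Fourier coefficient at every totally positive definite $t$ is $Z(t,\varphi)$.

More precisely, if $q\ge2$ there is a class $o_X\in\CH_0(X)$, of degree one if
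$F\ne\QQ$ and equal to zero if $F=\QQ$, such that for all these $t$ and all $\varphi$
\[
 Z(t,\varphi)=\Bigl(\sum_{x\in\Gamma\bs V^p,\ T(x)=t}\varphi(x)\Bigr)\,o_X .
\]
\end{maintheorem}

\begin{maincorollary}\label{cor:B}
Let $q\ge2$.
\begin{enumerate}
\item[(i)] If $p=1$, then $\thK$ is modular once the class $c$ in its constant term
is replaced by the cohomologous class $(-\lambda)^q$.
\item[(ii)] If $E/\QQ$ is abelian, the modular form of Theorem~\ref{thm:A} has
coefficient $Z(t,\varphi)$ at every $t$ of rank at least $p-1$.
\end{enumerate}
In particular, over abelian CM fields the Kudla Conjecture holds in signature
$(1,q)$. Together with~\cite{Raum}, it holds over these fields in every genus
whenever $\min\{p,q\}=1$.
\end{maincorollary}

The case $q=1$ of Theorem~\ref{thm:A} is Raum's. In that case the cycles need not be
proportional, as Heegner points on curves show. For $q\ge2$ the class $o_X$ behaves
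like the Beauville--Voisin class of a K3 surface~\cite{BV}, although $X$ is typically
of general type.

\begin{mainremark}
We do not prove the full conjecture for $q\ge2$. The genera $g<p$ remain open. For
$g=p$, the singular coefficients not covered by Corollary~\ref{cor:B} remain open,
too. They would follow if the Chern class $c^{p'}$ were a multiple of the canonical
class on the varieties of signature $(p',q)$, $1\le p'\le p$.
\end{mainremark}

The rational equivalences in Theorem~\ref{thm:A} come from a vanishing theorem. A
linear functional on the zero-cycles of a Picard modular surface yields, by Raum's
theorem, modular forms of genus $2$ and weight $3$. They transform like theta series
of a totally definite Hermitian space of dimension $3$, but the local components of
that space do not come from a global one. We call such a family an \emph{incoherent
theta map}; see Definition~\ref{def:theta}.

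\begin{maintheorem}[Incoherent vanishing]\label{thm:C}
Let $A$ be an incoherent theta map. Then every form $f$ in its image is a cusp form,
and for every totally positive definite $t\in\Herm_2(E)$ its $t$-th Fourier
coefficient satisfies
\[
 \int_{\SU(t)(F)\bs\SU(t)(\bA)}f_t(m(h))\,dh=0 .
\]
\end{maintheorem}

Incoherent spaces were introduced by Kudla~\cite{K97b}. The link between poles of
$L$-functions and theta lifts that we use goes back to Kudla--Rallis~\cite{KR}. The
integrals in Theorem~\ref{thm:C} are Shalika periods. The idea of studying them by a
theta lift to genus two symplectic groups is taken from
Furusawa--Morimoto~\cite{FM}; see also~\cite{GRS}.

We outline the proofs. Section~\ref{sec:prelim} collects the results on theta lifts
that we quote. In Section~\ref{sec:const} we show that an intertwining operator acts
on the constant term of $f$ both by $+1$ and by $-1$, so that $f$ is cuspidal. In
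Section~\ref{sec:period} we show that a nonzero period forces a pole of a standard
$L$-function. The pole produces a global Hermitian space, which contradicts
incoherence. In Section~\ref{sec:surface} we deduce that on a Picard modular surface
every $\SU(2)$-average of special points is a multiple of $\lambda^2$. Finally, in
Section~\ref{sec:kudla} we observe that special zero-cycles on $X$ are
$\SU(q)$-averages. For $q\ge2$ they can be computed on Picard modular surfaces inside
$X$, and we link these surfaces to each other by curves.

\section{Weil representations and theta lifts}\label{sec:prelim}

Let $\bA$ be the adeles of $F$, $\psi$ the standard additive character, and $\eta$
the quadratic character of $E/F$. Fix a unitary Hecke character $\chi$ of $E$ whose
restriction to $\bA^\times$ is $\eta$. We write $[H]=H(F)\bs H(\bA)$, and $L^S$ for
partial $L$-functions. Hermitian forms are linear in the second variable.

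\subsection{Incoherent theta maps}

Let $G_r=\U(r,r)$ be the quasi-split unitary group over $F$, with its elements
$m(a)=\diag(a,{}^t\bar a^{-1})$ and
$n(b)=\bigl(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\bigr)$. For a Hermitian
space $V_v$ of dimension $3$ over $E_v$, the Weil representation $\omega=\omega_{V_v}$
of $G_r(F_v)$ on $\cS(V_v^r)$ satisfies
\[
 \omega(m(a))\varphi(x)=\chi(\det a)|\det a|_E^{3/2}\varphi(xa),\qquad
 \omega(n(b))\varphi(x)=\psi(\tr bT(x))\,\varphi(x).
\]
It commutes with the linear action of $\U(V_v)$.

In Sections~\ref{sec:prelim}--\ref{sec:period} we fix a collection $\VV=(\VV_v)$ of
such spaces, with self-dual lattices at almost all places. We assume that it is
positive definite at all infinite places, and \emph{incoherent}: it is not the
collection of completions of a space over $E$. The Gaussian $\varphi_\infty$ on
$\VV_\infty^r$ generates an irreducible lowest weight module, which is a direct
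summand of $\omega_{\VV_\infty}$. Let $\cH_r$ be the space of holomorphic automorphic
forms on $G_r(\bA)$ that transform like $\varphi_\infty$ under the maximal compact
subgroup. These are the Hermitian Hilbert modular forms of weight $3$. We write
\[
 f_t(g)=\int_{[\Herm_2]}f(n(b)g)\,\psi(-\tr tb)\,db
\]
for the Fourier coefficients of $f\in\cH_2$, and $\U(t)\supset\SU(t)$ for the unitary
groups of $t$.

Embed $G_1$ in $G_2$ by means of the first coordinate. Let $P\subset G_2$ be the
Klingen parabolic subgroup with Levi factor $\{m(\diag(1,a))\,h: h\in G_1\}$ that
contains all $n(b)$. We write $f_P$ for the constant term of $f$ along $P$.

\begin{definition}\label{def:theta}
An \emph{incoherent theta map} is a $G_2(\bA_f)$-equivariant linear map
$A\colon\cS(\VV_f^2)\to\cH_2$ with the following properties.
\begin{enumerate}
\item[(i)] We have $A(\varphi)_0=0$ for all $\varphi$.
\item[(ii)] There is a $G_1(\bA_f)$-equivariant map $B\colon\cS(\VV_f)\to\cH_1$,
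invariant under a compact open subgroup of $\U(\VV_f)$, such that
\begin{equation}\label{eq:const}
 A(\varphi)_P\bigl(m(\diag(1,a))h\bigr)=\chi(a)|a|_E^{3/2}\,
 B\bigl(\varphi(\,\cdot\,,0)\bigr)(h)
 \quad\text{for } a\in\bA_E^\times,\ h\in G_1(\bA).
\end{equation}
\end{enumerate}
\end{definition}

By (i), the values of $B$ are cusp forms.

\subsection{Local and global theta correspondence}

\begin{theorem}\label{thm:local}
Let $V_v$ and $V'_v$ be Hermitian spaces of dimension $3$.
\begin{enumerate}
\item[(i)] If an irreducible representation of $G_2(F_v)$ is a quotient of both
$\omega_{V_v}$ and $\omega_{V'_v}$, then $V_v\cong V'_v$. This includes infinite $v$.
\item[(ii)] Let $v$ be finite, and let $\sigma_v$ be an irreducible quotient of the
representation $\omega_{V_v}$ of $G_1(F_v)$. The $\U(V_v)$-smooth vectors in
$\mathrm{Hom}_{G_1(F_v)}(\omega_{V_v},\sigma_v)$ form a module of finite length with
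irreducible socle.
\item[(iii)] If moreover $\sigma_v$ is unitary, the integral
$\int_{G_1(F_v)}\langle\varphi,\omega(h)\varphi'\rangle_{L^2}\,\sigma_v(h)u\,dh$
converges absolutely, and it is nonzero for some $\varphi,\varphi'$, and
$u\in\sigma_v$.
\item[(iv)] If all data are unramified at $v$ and $\pi_v$ is a spherical quotient of
the representation $\omega_{V_v}$ of $G_2(F_v)$, then for $w\mid v$ the Satake
parameter of its base change to $\GL_4(E_w)$ contains $\chi_w(\varpi_w)$.
\end{enumerate}
\end{theorem}

Part (i) follows from the conservation relations~\cite{SZ}, by which the first
occurrence indices in two distinct Witt towers add up to at least $10$. Part (ii) is
Howe duality~\cite{K86,GTak,Min}, and (iv) is the unramified
correspondence~\cite{K86,Min}. In (iii), the matrix coefficients of $\omega$ are
integrable because $\dim V_v>2$, and the nonvanishing is proved in~\cite[\S11]{GQT}.
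The $L^2$-product is taken linear in its first variable.

\begin{theorem}\label{thm:global}\leavevmode
\begin{enumerate}
\item[(i)] Let $\pi$ be an irreducible cuspidal representation of $G_2(\bA)$ such
that the standard $L$-function $L^S(s,\pi\times\chi^{-1})$ has a pole at $s=1$. Then
there is a Hermitian space $V'$ of dimension $3$ over $E$ such that every $\pi_v$ is
a quotient of $\omega_{V'_v}$.
\item[(ii)] Let $\Psi_s$ be a standard section of the Siegel degenerate principal
series of $G_3(\bA)$ for $\chi|\cdot|_E^s$, such that $\Psi_0$ is a Siegel--Weil
section attached to $\VV$. Then its Eisenstein series is holomorphic at $s=0$ and
vanishes there.
\end{enumerate}
\end{theorem}

Part (i) is a case of the nonvanishing criterion for theta lifts
in~\cite[\S\S9--10]{Yam}. It combines the doubling method with the regularized
Siegel--Weil formula~\cite{Ich}. Part (ii) is the vanishing of incoherent Eisenstein
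series; see~\cite{K97b} and, for unitary groups,~\cite{Tan,Ich}.

\section{Constant terms of incoherent theta maps}\label{sec:const}

For an irreducible cuspidal representation $\sigma$ of $G_1(\bA)$, let $I(s,\sigma)$
be the representation of $G_2(\bA)$ obtained by normalized induction from $P$ of
$\chi|\cdot|_E^s\otimes\sigma$. Since $\chi(\bar a)^{-1}=\chi(a)$, the global
intertwining operator $M(s)$ maps $I(s,\sigma)$ to $I(-s,\sigma)$. Both $M(s)$ and
the Eisenstein series $\mathcal E(s,\Phi)$ are holomorphic at $s=0$. The constant
term of $\mathcal E(s,\Phi)$ along $P$ is $\Phi+M(s)\Phi$, and $M(s)M(-s)=1$;
see~\cite[IV.1]{MW}. The square root of the modulus character of $P$ is
$|a|_E^{3/2}$. Hence the constant terms in~\eqref{eq:const} lie in
$\bigoplus_\sigma I(0,\sigma)$.

\subsection{The sign of a constant term}

\begin{lemma}\label{la:plus}
If $f$ is an automorphic form on $G_2(\bA)$ with $f_P\in\bigoplus_\sigma I(0,\sigma)$,
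then $M(0)f_P=f_P$.
\end{lemma}

\begin{proof}
By Franke's theorem~\cite{Franke}, $f$ is a finite sum of cusp forms and of Laurent
coefficients of cuspidal Eisenstein series. Take constant terms along $P$, project to
cusp forms on the Levi factor, and then project to the generalized eigenspace of
$\bA_E^\times$ for the character in~\eqref{eq:const}. This does not change $f_P$. It
removes all summands except for the Laurent coefficients at $s=0$ of the series
attached to the $I(s,\sigma)$.

Identify $I(s,\sigma)$ with $I(0,\sigma)$ by means of the factor $e^{sH}$, where
$H=\log|a|_E$ in the Iwasawa decomposition. We obtain a Laurent polynomial $\Phi(s)$
with values in $\bigoplus_\sigma I(0,\sigma)$ such that
\[
 f_P=\Res_{s=0}\bigl(\Phi(s)e^{sH}+M(s)\Phi(s)e^{-sH}\bigr)
    =\Res_{s=0}\,\Xi(s)e^{sH},\qquad \Xi(s)=\Phi(s)-M(-s)\Phi(-s).
\]
No positive power of $H$ occurs in $f_P$. So $\Xi$ has at most a simple pole, with
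residue $f_P$. Now take residues in the identity $M(s)\Xi(s)=-\Xi(-s)$.
\end{proof}

\subsection{The sign of an incoherent section}

Let $\sigma$ be cuspidal, and assume that $\sigma_\infty$ is the module generated by
the Gaussian. Let $S$ be a finite set of finite places outside of which all data are
unramified, and assume that $\sigma_v$ is a quotient of $\omega_{\VV_v}$ for $v\in S$.
Write $u^S$ for the product of the spherical vectors and the lowest weight vectors of
$\sigma$ at the places outside $S$. Write $\varphi^S$ for the characteristic function
of the self-dual lattices at the finite places outside $S$, in any genus.

Let $\cT$ be the space of $\U(\VV_S)$-smooth vectors in
$\mathrm{Hom}_{G_1(F_S)}(\cS(\VV_S),\sigma_S)$. For $R\in\cT$ and
$\varphi\in\cS(\VV_S^2)$, let $\Phi_{R,\varphi}\in I(0,\sigma)$ be the section that
is spherical at the finite places outside $S$, transforms like the Gaussian under the
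maximal compact subgroup at infinity, and satisfies
\[
 \Phi_{R,\varphi}(g)=R\bigl((\omega(g)\varphi)(\,\cdot\,,0)\bigr)\otimes u^S
 \quad\text{for } g\in G_2(F_S).
\]
We set
\[
 \cT^\pm=\{R\in\cT: M(0)\Phi_{R,\varphi}=\pm\Phi_{R,\varphi}
 \text{ for all }\varphi\}.
\]
These are $\U(\VV_S)$-submodules of $\cT$, and $\cT^+\cap\cT^-=0$.

\begin{lemma}\label{la:minus}
We have $\cT^-\ne0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:local}(iii), there are $\varphi'\in\cS(\VV_S)$ and
$u_S\in\sigma_S$ such that
\[
 R(\varphi_1)=\int_{G_1(F_S)}\langle\varphi_1,\omega(h)\varphi'\rangle_{L^2}\,
 \sigma_S(h)u_S\,dh
\]
defines a nonzero element $R$ of $\cT$. We show that $R\in\cT^-$. Fix
$\varphi\in\cS(\VV_S^2)$. Extend $\varphi$ and $\varphi'$ to adelic functions by
$\varphi^S$ and the Gaussians, and put $u=u_S\otimes u^S$.

We use the pullback formula of Garrett~\cite{Gar}; see~\cite[\S22]{Shi} for unitary
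groups. View $G_3$ as the unitary group of the sum of the skew-Hermitian space of
$G_2$ and the negative of that of $G_1$. As its Siegel parabolic subgroup take the
stabilizer of the Lagrangian spanned by the isotropic line that defines $P$ and by
the diagonal copy of the space of $G_1$. The Siegel--Weil section attached to
$\varphi\otimes\overline{\varphi'}$ then satisfies
\[
 \Psi_0(g,h)=\chi(\det h)\,
 \bigl\langle(\omega(g)\varphi)(\,\cdot\,,0),\,\omega(h)\varphi'\bigr\rangle_{L^2}
 \quad\text{on } G_2(\bA)\times G_1(\bA);
\]
compare~\cite[\S1]{HKS}. Let $\Psi_s$ be its standard extension, with Eisenstein
series $\mathcal E_3(s,\Psi)$. The group $G_2\times G_1$ has two orbits on
Lagrangians, and the smaller one does not contribute against a cusp form. For large
$\mathrm{Re}(s)$, unfolding therefore gives
\begin{equation}\label{eq:pullback}
 \int_{[G_1]}\mathcal E_3(s,\Psi)(g,h)\,\chi^{-1}(\det h)\,u(h)\,dh
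 =\mathcal E(s,\Phi_s)(g),
\end{equation}
where
\[
 \Phi_s(g)=\int_{G_1(\bA)}\Psi_s(g,h)\chi^{-1}(\det h)\,\sigma(h)u\,dh .
\]

This section is a product of local doubling integrals for $G_1$ at $s+\frac12$. By
the unramified computation~\cite{GPSR,Li}, the finite places outside $S$ contribute
the spherical section times
\[
 C(s)=\frac{L^S(s+1,\sigma\times\chi^{-1})}{\zeta_F^S(2s+2)\,L^S(2s+3,\eta)} .
\]
The base change of $\sigma$ to $\GL_2(\bA_E)$ is an isobaric sum of unitary cuspidal
representations~\cite{Rog}. By~\cite{JS}, the function $C(s)$ thus has no zero at
$s=0$.

The remaining local integrals converge absolutely for $\mathrm{Re}(s)>-\frac12$. At
$s=0$, the places in $S$ contribute $R((\omega(g)\varphi)(\,\cdot\,,0))$. At infinity
the matrix coefficient of the Gaussian is that of the lowest weight vector of
$\sigma_\infty$, so we obtain a positive multiple of that vector. Hence $\Phi_s/C(s)$
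is holomorphic at $s=0$, and its value there is a nonzero multiple of
$\Phi_{R,\varphi}$.

By Theorem~\ref{thm:global}(ii), the continuation of the left hand side
of~\eqref{eq:pullback} vanishes at $s=0$. Dividing by $C(s)$, we find
$\mathcal E(0,\Phi_{R,\varphi})=0$. The vanishing of its constant term says that
$M(0)\Phi_{R,\varphi}=-\Phi_{R,\varphi}$.
\end{proof}

\begin{proposition}\label{prop:cusp}
For an incoherent theta map $A$ we have $B=0$, and all $A(\varphi)$ are cusp forms.
\end{proposition}

\begin{proof}
Suppose that the projection $B_\sigma$ of $B$ to some irreducible cuspidal $\sigma$
is nonzero. For sufficiently large $S$, the assumptions of this subsection hold, and
\[
 B_\sigma(\varphi_1\otimes\varphi^S)=R_0(\varphi_1)\otimes u^S
\]
for a nonzero $R_0\in\cT$. By~\eqref{eq:const}, the $\sigma$-component of
$A(\varphi\otimes\varphi^S)_P$ is $\Phi_{R_0,\varphi}$. Lemma~\ref{la:plus} gives
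$R_0\in\cT^+$.

So $\cT^+$ and $\cT^-$ are nonzero submodules of $\cT$ with trivial intersection. On
the other hand, $\cT$ is the tensor product of the local modules in
Theorem~\ref{thm:local}(ii), and hence it has finite length and irreducible socle.
This contradiction shows that $B=0$. The constant terms of $A(\varphi)$ along both
maximal parabolic subgroups now vanish.
\end{proof}

\section{Periods of incoherent cusp forms}\label{sec:period}

Throughout this section, $\pi$ is an irreducible cuspidal representation of
$G_2(\bA)$ such that every $\pi_v$ is a quotient of $\omega_{\VV_v}$. We assume that
the integral in Theorem~\ref{thm:C} is nonzero for some $f\in\pi$ and some totally
positive definite $t$. Our goal is a contradiction.

By Fourier expansion along $\det\colon\U(t)\to\U(1)$, there is a character $\alpha$
of $[\U(1)]$ with
\begin{equation}\label{eq:shalika}
 \int_{[\U(t)]}f_t(m(h))\,\alpha^{-1}(\det h)\,dh\ne0 .
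\end{equation}
In particular, the central character of $\pi$ is $\alpha^2$.

\subsection{Passage to an orthogonal group}

We recall the exceptional isogeny in type $A_3=D_3$. Let
\[
 \tilde G=\{(g,z)\in G_2\times\U(1):\det g=z^2\}.
\]
The operators $\rho(g,z)=z^{-1}\wedge^2g$ preserve a quadratic space $Y$ over $F$
with $Y\otimes E=\wedge^2E^4$. It has dimension $6$, Witt index $2$, and discriminant
character $\eta$. With $H=\SO(Y)$ we have an exact sequence
\[
 1\longrightarrow\U(1)\longrightarrow\tilde G\xrightarrow{\ \rho\ }H\longrightarrow1,
\]
in which $\U(1)$ is embedded by $z\mapsto(z,z^2)$.

Write $Y=Fy_0\oplus Y_0\oplus Fy_0'$, where $y_0,y_0'$ is a hyperbolic pair and $y_0$
spans the line that the Siegel parabolic subgroup preserves. We identify $n(b)$ with
$\rho(n(b),1)$. These elements form the unipotent radical $N\cong Y_0$ of the
stabilizer of $Fy_0$. There is an anisotropic vector $y_1\in Y_0$ with
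\[
 n(b)y_1=y_1+\tr(tb)\,y_0 .
\]
The map $h\mapsto\rho(m(h),\det h)$ identifies $\U(t)/\U(1)$ with
$H_0=\SO(Y_0\cap y_1^\perp)$. This is the projective unit group of a totally definite
quaternion algebra. For a cusp form $f'$ on $H(\bA)$ we set
\[
 \mathcal P(f')=\int_{[H_0]}\int_{[N]}f'(n(b)h)\,\psi(-\tr tb)\,db\,dh .
\]

\begin{lemma}\label{la:transfer}
There is an irreducible cuspidal representation $\pi'$ of $H(\bA)$ on which
$\mathcal P$ is nonzero, and whose standard Satake parameter at almost every $v$ is
as follows.
\begin{enumerate}
\item[(i)] If $v$ is split, $w\mid v$, and the base change of $\pi$ has parameter
$\{\beta_1,\dots,\beta_4\}$ at $w$, then it is $\{\beta_i\beta_j/\alpha_w\}_{i<j}$.
Here $\alpha_w$ is the value at $\varpi_w$ of the Hecke character
$\alpha_E(a)=\alpha(a/\bar a)$.
\item[(ii)] If $v$ is inert, then it is $\{\pm1,\pm\xi,\pm\xi^{-1}\}$ for some
$\xi\in\CC^\times$, and the base change of $\pi$ has parameter
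$\{-1,-1,-\xi^2,-\xi^{-2}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The connecting homomorphism identifies $H(F_v)/\rho(\tilde G(F_v))$ with
$F_v^\times/\mathrm{N}E_v^\times$, and likewise over $F$. By the Hasse norm theorem,
$H(F)\cap\rho(\tilde G(\bA))=\rho(\tilde G(F))$. The group
$H^+=H(F)\rho(\tilde G(\bA))$ is open of index two in $H(\bA)$. Since $\pi$ has
central character $\alpha^2$, we can define
\[
 f'\bigl(\gamma\,\rho(g,z)\bigr)=\alpha^{-1}(z)f(g)\quad\text{for }\gamma\in H(F),
 \qquad f'=0\quad\text{outside } H^+.
\]
This is a cusp form, because $\rho$ is an isomorphism on unipotent subgroups.

On $H_0$ the connecting homomorphism is the reduced norm. By the Hasse--Schilling
theorem, $H_0(\bA)\cap H^+$ is therefore the product of $H_0(F)$ and the image of
$\U(t)(\bA)$. Thus $\mathcal P(f')$ is a positive multiple of~\eqref{eq:shalika}. We
choose $\pi'$ such that $\mathcal P$ is nonzero on the projection of $f'$ to $\pi'$.

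At almost every $v$, the unramified character that defines $\pi'_v$ pulls back under
$\rho$ to a Weyl conjugate of the one that defines $\pi_v\otimes\alpha_v^{-1}$. If
$v$ is split, then $H$ has weights $a_ia_j/z$ on $(\diag(a_1,\dots,a_4),z)$, which
gives (i).

Let $v$ be inert, and let $\pi_v$ be defined by the character
$m(\diag(a_1,a_2))\mapsto\mu_1^{k_1}\mu_2^{k_2}$, where $k_i=\operatorname{ord}a_i$.
We have $\chi_v(\varpi_v)=-1$, so by Theorem~\ref{thm:local}(iv) we may assume
$\mu_2=-1$. The two split coordinates on the torus of $H$ are $a_1a_2/z$ and
$a_1/(\bar a_2z)$, of valuations $k_1+k_2$ and $k_1-k_2$. So the parameter of
$\pi'_v$ is $\{1,-1,\xi^{\pm1},\xi'^{\pm1}\}$ with $\xi\xi'=\mu_1$ and $\xi/\xi'=-1$.
This is (ii).
\end{proof}

\subsection{The lift to \texorpdfstring{$\Sp_4$}{Sp4}}

\begin{lemma}\label{la:generic}
There is a globally generic, irreducible cuspidal representation $\Pi$ of
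$\Sp_4(\bA)$ such that, for almost all $v$, the standard Satake parameter of $\pi'_v$
is the union of $\{1\}$ and the standard parameter of $\Pi_v$ twisted by $\eta_v$.
\end{lemma}

\begin{proof}
Consider the theta lift to $\Sp_4$ of $f'\in\pi'$ with respect to
$\phi\in\cS(Y(\bA)^2)$. We compute one of its Whittaker coefficients, as
in~\cite{GRS,FM}. The Fourier coefficient along the Siegel radical whose index is the
Gram matrix of $(y_1,y_0)$ is a sum over pairs $(y,y')$ with this Gram matrix. The
remaining simple root subgroup acts by $(y,y')\mapsto(y+ry',y')$, and we integrate
over it against $\psi(-r)$. This removes the pairs with $y'=0$.

By Witt's theorem the other pairs form one $H(F)$-orbit. The stabilizer of
$(y_1,y_0)$ is $H_1=H_0\ltimes\{n(b):\tr tb=0\}$, and the root subgroup acts on this
pair as $N$ does. So the Whittaker coefficient equals
\[
 \int_{H_1(\bA)\bs H(\bA)}\phi(h^{-1}y_1,h^{-1}y_0)\,\mathcal P(\pi'(h)f')\,dh .
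\]
The function $\mathcal P(\pi'(h)f')$ is bounded, continuous, and not identically
zero. At finitely many places we can concentrate $\phi$ near any given point of the
orbit. By absolute convergence, the nonintegral points of the orbit at the remaining
places contribute arbitrarily little if that finite set is large. Hence the integral
is nonzero for some $\phi$.

Next we show that the lift is cuspidal. Otherwise, by the tower
property~\cite{Ra84}, $\pi'$ has a nonzero cuspidal lift to $\SL_2$. By the
unramified correspondence~\cite{Ra82}, the parameter of $\pi'_v$ at almost every
inert $v$ is then
\[
 \{\mathrm Nv,\ 1,\ \mathrm Nv^{-1},\ -\kappa,\ -1,\ -\kappa^{-1}\},
\]
where $\{\kappa,1,\kappa^{-1}\}$ is the parameter of a cuspidal representation of
$\SL_2(\bA)$. By Lemma~\ref{la:transfer}(ii) this set is stable under negation, so
$\kappa=\mathrm Nv^{\pm1}$. That is impossible for a generic unitary representation.

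We let $\Pi$ be an irreducible summand of the lift with nonzero Whittaker
coefficient. The relation between the parameters is again~\cite{Ra82}.
\end{proof}

\begin{lemma}\label{la:pole}
The function $L^S(s,\pi\times\chi^{-1})$ has a pole at $s=1$.
\end{lemma}

\begin{proof}
Put $\delta=\alpha_E\chi^{-2}$, a unitary Hecke character of $E$. We claim that for
large $S$
\begin{equation}\label{eq:factor}
 L^S(s,\pi\times\chi^{-1})=L^S(s,\pi')\,L^S(s,\delta).
\end{equation}
At an inert place $\delta_v$ is trivial, and the equality of Euler factors follows
from Lemma~\ref{la:transfer}(ii).

Let $v$ be split. The parameter of $\pi'_v$ contains $1$ by Lemma~\ref{la:generic},
and $\beta_1\beta_2\beta_3\beta_4=\alpha_w^2$. So the $\beta_i$ fall into two pairs,
each with product $\alpha_w$. By Theorem~\ref{thm:local}(iv), one of the $\beta_i$ is
$\chi_w(\varpi_w)$. Dividing by this number, we see that $\pi\times\chi^{-1}$ has
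parameter
\[
 \{1,\delta_w,\gamma_1,\gamma_2\},\qquad \gamma_1\gamma_2=\delta_w=\delta(\varpi_w),
\]
at $w$, and the inverse parameter at $\bar w$. By Lemma~\ref{la:transfer}(i), the
parameter of $\pi'_v$ is $\{1,1,\gamma_1^{\pm1},\gamma_2^{\pm1}\}$. This
proves~\eqref{eq:factor}.

Lemma~\ref{la:generic} gives $L^S(s,\pi')=\zeta_F^S(s)\,L^S(s,\Pi\times\eta)$. Since
$\Pi$ is generic and cuspidal, $L^S(s,\Pi\times\eta)$ has no zero at $s=1$
by~\cite[Theorem~5.1]{Sha}. Nor has $L^S(s,\delta)$. So the pole of $\zeta_F^S$
survives in~\eqref{eq:factor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The image of $A$ consists of cusp forms by Proposition~\ref{prop:cusp}. If one of the
periods is nonzero, then it is nonzero on the projection of this image to some
irreducible cuspidal $\pi$. At finite places $\pi_v$ is a quotient of
$\omega_{\VV_v}$ by equivariance. At infinity this holds because $\pi_\infty$ is the
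irreducible lowest weight module with the same lowest $K$-type as the Gaussian.

By Lemma~\ref{la:pole} and Theorem~\ref{thm:global}(i), there is a global space $V'$
such that every $\pi_v$ is also a quotient of $\omega_{V'_v}$.
Theorem~\ref{thm:local}(i) gives $V'_v\cong\VV_v$ for all $v$. This contradicts the
incoherence of $\VV$.
\end{proof}

\section{Zero-cycles on Picard modular surfaces}\label{sec:surface}

We return to the notation of the introduction and put $G=\SU(V)$. The determinants of
elements of $\Gamma$ are roots of unity, so $\Gamma\subset G(F)$ by neatness. Write
$\Gamma=G(F)\cap K_\Gamma$ with $K_\Gamma\subset G(\bA_f)$ compact open. Strong
approximation gives
\[
 X=G(F)\bs D\times G(\bA_f)/K_\Gamma .
\]
We denote the points of $X$, and their classes in $\CH_0(X)$, by $[z,h]$. A totally
positive definite subspace $U\subset V$ of dimension $p$ defines a point
$z_U=U^\perp\otimes_E\CC$ of $D$. If $U'$ is contained in $U$ or in $U^\perp$, then
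$\SU(U')(F)$ fixes $z_U$, and we define the average
\[
 \mathrm{av}(U,U')=\int_{\SU(U')(F)\bs\SU(U')(\bA_f)}[z_U,h]\,dh\ \in\CH_0(X)
\]
with respect to the invariant probability measure. It is a finite sum.

\subsection{The generating series in adelic form}

In this subsection $V$ has signature $(2,1)$ at $v_1$. Let $\VV$ agree with $V$ at
the finite places and be positive definite at infinity. It is incoherent. For neat
compact open $K\subset\U(V)(\bA_f)$ let
\[
 \mathrm{Sh}_K=\U(V)(F)\bs D\times\U(V)(\bA_f)/K .
\]
The weighted special cycles $Z(t,\varphi)$ on $\mathrm{Sh}_K$ are defined
in~\cite[\S3]{Liu}. If $t=T(x)$ is totally positive definite of size $2$, $U$ is the
span of $x$, and $\U_x=\U(U^\perp)$, then
\begin{equation}\label{eq:adelic}
 Z(t,\varphi)=\sum_{h\in\U_x(F)\bs\U(V)(\bA_f)/K}\varphi(h^{-1}x)\,[z_U,h].
\end{equation}
For totally positive semi-definite $t$ of size $r$, set
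$W_t(g_\infty)=(\omega(g_\infty)\varphi_\infty)(y)$, where $y\in\VV_\infty^r$ has
$T(y)=t$. The next statement combines~\cite[Theorem~3.5]{Liu} with the convergence
proved in~\cite[Theorem~A]{Raum}.

\begin{theorem}[Liu, Raum]\label{thm:raum}
Let $r\in\{1,2\}$, let $\ell$ be a linear functional on $\CH^r(\mathrm{Sh}_K)_\CC$,
and let $\varphi\in\cS(\VV_f^r)$ be $K$-invariant. Then
\[
 g\longmapsto\sum_t\ell\bigl(Z(t,\omega(g_f)\varphi)\bigr)\,W_t(g_\infty)
\]
converges absolutely and defines an element of $\cH_r$.
\end{theorem}

\begin{lemma}\label{la:thetamap}
If $\ell$ is a functional on $\CH^2(\mathrm{Sh}_K)_\CC$ with $\ell(\lambda^2)=0$, then
this construction, preceded by averaging $\varphi$ over $K$, is an incoherent theta
map $A$. The associated map $B$ is the one of genus $1$ for the functional
$Z\mapsto-\ell(\lambda\cdot Z)$.
\end{lemma}

\begin{proof}
We have $Z(0,\varphi)=\varphi(0)\lambda^2$, which gives
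Definition~\ref{def:theta}(i). The constant term along the center of the unipotent
radical of $P$ consists of the terms with $t=\diag(t_1,0)$. For these we have
$Z(t,\varphi)=-\lambda\cdot Z(t_1,\varphi(\,\cdot\,,0))$. Their sum is invariant under
the whole unipotent radical, and the formulas for $\omega$ yield~\eqref{eq:const}.
\end{proof}

\subsection{Relations on a connected surface}

Now let $V$ have signature $(2,1)$ or $(1,2)$ at $v_1$. A plane in $V$ that is
indefinite at $v_1$ defines a Shimura curve with a finite map $\iota\colon C\to X$.
We call it a \emph{special curve}.

\begin{proposition}\label{prop:surface}\leavevmode
\begin{enumerate}
\item[(i)] For every special curve we have $\iota_*\iota^*\lambda\in\QQ\lambda^2$.
\item[(ii)] Let $U$ be totally positive definite of dimension $p$, and let $U'$ be
the one among $U$ and $U^\perp$ that has dimension $2$. Then
$\mathrm{av}(U,U')\in\QQ\lambda^2$.
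\item[(iii)] If $F=\QQ$, then $\lambda^2=0$ in $\CH_0(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first reduce to signature $(2,1)$. If $V$ has signature $(1,2)$, let $V^*$ be the
dual space. Scale its form by an element of $F$ that is negative at $v_1$ and
positive at the other infinite places. Then $V^*$ has signature $(2,1)$ at $v_1$ and
is positive definite elsewhere. Passing to annihilators identifies the two domains
holomorphically. This identification respects $\Gamma$, $\det\cN$, special curves,
and the averages in (ii).

So let the signature be $(2,1)$, and let $\ell_0$ be a functional on $\CH_0(X)_\CC$.
Decompose $V$ into three orthogonal lines, two of which span the plane in (i) or (ii).
Choose a lattice that is a direct sum of lattices in these lines. Let
$K\subset\U(V)(\bA_f)$ be its principal congruence subgroup of a level so divisible
that $K$ is neat and $K\cap G(\bA_f)\subset K_\Gamma$. For each of the three lines $l$
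we have
\begin{equation}\label{eq:det}
 \det K=\det\bigl(K\cap\U(l)(\bA_f)\bigr).
\end{equation}
The components of $\mathrm{Sh}_K$ are indexed by $\U(1)(F)\bs\U(1)(\bA_f)/\det K$, and
the identity component $X'$ is a finite cover of $X$. Let $\ell$ be the functional on
$\CH_0(\mathrm{Sh}_K)_\CC$ that restricts to $X'$, pushes forward to $X$, and applies
$\ell_0$. For (i) and (ii) we assume $\ell_0(\lambda^2)=0$ and must show that $\ell_0$
kills the class in question. Then $\ell(\lambda^2)=0$, so Lemma~\ref{la:thetamap}
provides $A$ and $B$.

(i) Let the plane be $x^\perp$, and put $t=\langle x,x\rangle$. Choose a $K$-invariant
$\varphi$ whose restriction to the vectors of norm $t$ is the characteristic function
of $Kx$. Then $Z(t,\varphi)$ is the pushforward of the Shimura curve for $\U(x^\perp)$
of level $K\cap\U(x^\perp)(\bA_f)$. By~\eqref{eq:det}, exactly one component of this
curve maps to $X'$, and it is a finite cover of $C$. Since $B=0$ by
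Proposition~\ref{prop:cusp}, we have $\ell(\lambda\cdot Z(t,\varphi))=0$. Hence
$\ell_0(\iota_*\iota^*\lambda)=0$.

(ii) Let $x$ be a basis of $U$ and $t=T(x)$. It identifies $\SU(t)$ with $\SU(U)$.
Choose $\varphi$ as before, now in genus $2$. For $a\in\SU(t)(\bA_f)$ we have
$(\omega(m(a))\varphi)(y)=\varphi(ya)$, so that~\eqref{eq:adelic} gives
\[
 Z\bigl(t,\omega(m(a))\varphi\bigr)
 =\sum_{h\in\U_x(F)\bs\U_x(\bA_f)/(K\cap\U_x(\bA_f))}[z_U,ah].
\]
By~\eqref{eq:det}, only the term $h=1$ lies on $X'$. Further, $W_t(m(a))$ is a nonzero
constant for $a\in\SU(t)(F_\infty)$. So the integral of $A(\varphi)_t$ in
Theorem~\ref{thm:C} is a nonzero multiple of $\ell_0(\mathrm{av}(U,U))$, which
therefore vanishes.

(iii) We use the comparison of growth rates from~\cite{Bru}. Now $\ell_0$ is
arbitrary. As $V$ is isotropic, it contains a vector $x$ of norm $t>0$ such that
$x^\perp$ is a hyperbolic plane. Every vector of norm $tk^2$, $k\ge1$, has the same
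property, and so defines a noncompact modular curve. On such a curve $\lambda$ is
torsion, because the discriminant $\Delta$ has no zeros. Thus
$\lambda\cdot Z(tk^2,\varphi)=0$ for all $\varphi$.

Let $\varphi$ be the characteristic function of a $K$-stable lattice containing $x$.
By Theorem~\ref{thm:raum}, the numbers $\ell(\lambda\cdot Z(n,\varphi))$ are the
coefficients of an elliptic modular form of weight $3$. Comparing constant terms at
all cusps, we see that it is the sum of a cusp form and $-\ell(\lambda^2)$ times the
Siegel Eisenstein series of $\varphi$.

Let $k$ run through large primes. The Eisenstein coefficient at $tk^2$ is a nonzero
constant times $k^4$ times a product of local densities. The densities away from $k$
are those of $t$, which are positive, and the density at $k$ is bounded below. The
coefficient of the cusp form is $O(k^3)$. Hence $\ell(\lambda^2)=0$, and so
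$\ell_0(\lambda^2)=0$.
\end{proof}

\section{Application to the Kudla Conjecture}\label{sec:kudla}

We now let $p\ge1$ and $q\ge2$ be arbitrary.

\subsection{The canonical class}

A \emph{frame} is a decomposition of $V$ into orthogonal lines. Exactly $p$ of them
are totally positive, and the other $q$ are negative at $v_1$. Let $W$ be a sum of
lines of a frame that is indefinite at $v_1$, and let $X_W$ be its Shimura variety for
$\Gamma\cap\SU(W)(F)$. Adding the remaining negative lines of the frame to a maximal
negative subspace of $W\otimes_E\CC$ defines a finite map $\iota\colon X_W\to X$. It
satisfies $\iota^*\lambda=\lambda$. For $\dim W=2$ or $3$ we call it a \emph{curve} or
a \emph{surface of the frame}. If $F\ne\QQ$, we set
\[
 o(X_W)=\frac{\iota_*(\lambda^d)}{\deg\lambda^d}\in\CH_0(X),\qquad d=\dim X_W .
\]
The denominator is positive, since $\lambda$ is ample.

\begin{lemma}\label{la:canonical}
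If $F\ne\QQ$, then $o(X_W)$ is the same class $o_X$ for all curves and surfaces of all
frames.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:surface}(i) and comparison of degrees, a surface of a frame
has the same class as each of the curves of that frame that it contains. Two curves
of a frame whose planes share a line lie on a common surface. So the class depends
only on the frame.

Suppose that two frames differ in only two lines. Since $p\ge1$ and $q\ge2$, we can
add a third line to these so that the sum is indefinite. This gives a surface that
belongs to both frames, and so they have the same class.

It remains to connect any two frames by such steps, which is Witt's chain argument.
Let $x$ span a line of the second frame, and write $x=x_1+\dots+x_r$ with nonzero
$x_i$ in distinct lines of the first. If $r\ge2$, some $x_i+x_j$ is anisotropic: for
$r=2$ it is $x$, and for $r\ge3$ three nonzero norms cannot have pairwise sums zero.
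Replace the lines of $x_i$ and $x_j$ by the line of $x_i+x_j$ and its complement in
their span. This lowers $r$. Eventually $Ex$ belongs to both frames, and we continue
by induction in $x^\perp$.
\end{proof}

If $F=\QQ$ we set $o_X=0$.

\begin{lemma}\label{la:average}
Let $U\subset V$ be totally positive definite of dimension $p$. For every
$g\in G(\bA_f)$, the mean of $h\mapsto[z_U,hg]$ over
$\SU(U^\perp)(F)\bs\SU(U^\perp)(\bA_f)$ is $o_X$.
\end{lemma}

\begin{proof}
Choose a plane $U'\subset U^\perp$, which is possible because $q\ge2$. Choose a frame
that refines the decomposition into $U$, $U'$, and their common complement. Let $W$ be
the sum of $U'$ and one positive line of this frame. Then $\mathrm{av}(U,U')$ is the
pushforward of the corresponding average on the surface $X_W$, of signature $(1,2)$.
Proposition~\ref{prop:surface}(ii), with Lemma~\ref{la:canonical} if $F\ne\QQ$ and
with Proposition~\ref{prop:surface}(iii) if $F=\QQ$, shows that
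$\mathrm{av}(U,U')=o_X$.

By strong approximation, any $g'\in G(\bA_f)$ lies in $\gamma K_\Gamma$ for some
$\gamma\in G(F)$. Hence
\begin{equation}\label{eq:translate}
 \int_{\SU(U')(F)\bs\SU(U')(\bA_f)}[z_U,hg']\,dh
 =\mathrm{av}(\gamma^{-1}U,\gamma^{-1}U')=o_X .
\end{equation}

Let $\ell$ be a functional on $\CH_0(X)_\CC$. The function
$\Lambda(h)=\ell([z_U,hg]-o_X)$ is a smooth function on the compact space
$\SU(U^\perp)(F)\bs\SU(U^\perp)(\bA_f)$. By~\eqref{eq:translate}, the period over
$\SU(U')$ vanishes on the module generated by the right translates of $\Lambda$. The
smooth functions on this space form a semisimple representation, whose trivial
isotypic component consists of the constants. So the module generated by $\Lambda$
contains the constant function given by the mean of $\Lambda$. The period of a
constant is that constant, and therefore the mean is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
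The case $q=1$ is contained in~\cite[Theorem~A]{Raum}, so let $q\ge2$. We may assume
that $t=T(x)$ for some $x\in V^p$. Let $U$ be the span of $x$. By Witt's theorem
$G(F)$ acts transitively on the tuples with Gram matrix $t$, with stabilizer
$G_x=\SU(U^\perp)$. Since $G(\bA_f)=G(F)K_\Gamma$, we have
\[
 Z(t,\varphi)=\sum_{g\in G_x(F)\bs G(\bA_f)/K_\Gamma}\varphi(g^{-1}x)\,[z_U,g].
\]
Group the terms according to the double cosets $G_x(\bA_f)gK_\Gamma$, on which the
weight $\varphi(g^{-1}x)$ is constant. The groups $G_x(F)\cap hK_\Gamma h^{-1}$ are
finite and neat, hence trivial. So all terms in one double coset carry the same mass
in $G_x(F)\bs G_x(\bA_f)$. By Lemma~\ref{la:average}, the sum of their points is their
number times $o_X$. This proves the formula for $Z(t,\varphi)$.

If $F=\QQ$, the required modular form is $0$. If $F\ne\QQ$, then $X$ is compact. By
the theorem of Kudla--Millson~\cite{KM}, the series
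$\sum_t\deg Z(t,\varphi)\,e(t\tau)$, taken over all totally positive semi-definite
$t$, is a Hermitian Hilbert modular form of weight $p+q$ for the Weil representation.
Its product with $o_X$ is the required form.
\end{proof}

\subsection{Singular coefficients}

Let $\cV\supset\cN$ be the flat bundle on $X$ with fiber $V\otimes_E\CC$. The next
lemma follows from an argument of Maillot--R\"ossler~\cite{MR}, which we include for
completeness.

\begin{lemma}\label{la:chern}
If $E/\QQ$ is abelian, then $\ch_k(\cV)=0$ in $\CH^k(X)$ for all $k\ge1$.
\end{lemma}

\begin{proof}
Let $E\subset\QQ(\mu_n)$, and let $L\subset V$ be a $\Gamma$-stable
$\mathcal O_E$-lattice. A CM type of $E$ and the subbundle $\cN$ make $L$ into a
polarizable variation of Hodge structure of type $\{(-1,0),(0,-1)\}$. Thus
$L\otimes_{\mathcal O_E}\ZZ[\mu_n]$ is the first homology of an abelian scheme
$\mathcal A\to X$ with an action of $\ZZ[\mu_n]$. Its first de Rham cohomology is a
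sum of bundles $\cV_a$, $a\in(\ZZ/n)^\times$, on which $\zeta\in\mu_n$ acts by
$\zeta^a$. We have $\cV_{-a}\cong\cV_a^\vee$, and one of the $\cV_a$ is $\cV^\vee$.

For $\zeta\ne1$, the fixed scheme of $\zeta$ on $\mathcal A$ is finite \'etale over
$X$. Apply the Lefschetz--Riemann--Roch theorem~\cite{BFQ} to
$\mathcal O_{\mathcal A}$. It says that $\prod_{a,j}(1-\zeta^ae^{x_{a,j}})$ is the
degree of this fixed scheme, where the $x_{a,j}$ are the Chern roots of $\cV_a$.
Taking logarithms, we get
\[
 \sum_a\mathrm{Li}_{1-k}(\zeta^a)\,\ch_k(\cV_a)=0
 \qquad\text{for } k\ge1,\ \zeta\in\mu_n\setminus\{1\}.
\]

Expand $a\mapsto\ch_k(\cV_a)$ in Dirichlet characters $\nu$. Only those with
$\nu(-1)=(-1)^k$ occur. The relations for all conjugates of $\zeta$ show that the
coefficient of $\nu$ is annihilated by $\sum_a\nu(a)\mathrm{Li}_{1-k}(\zeta^a)$. If
$\nu$ is nontrivial, take $\zeta$ of order equal to its conductor. The sum is then a
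nonzero multiple of the Dirichlet $L$-value $L(1-k,\bar\nu)$, which is nonzero by the
parity of $\nu$. If $\nu$ is trivial, take $\zeta$ of prime order $r$. The sum is then
a nonzero multiple of $(r^k-1)\zeta_\QQ(1-k)$, which is nonzero because $k$ is even.
So all coefficients vanish.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Let $p=1$. We claim that $\lambda^q\in\QQ\,o_X$. For $q=2$ this follows from
Lemma~\ref{la:canonical} and Proposition~\ref{prop:surface}(iii). For $q>2$, apply
Liu's theorem on divisors~\cite[Theorem~3.5]{Liu} to the scaled dual space $V^*$ of
signature $(q,1)$. A nonzero constant is not a modular form of positive weight, so
$\lambda$ lies in the span of the special divisors. These are images of varieties
$X_W$ of signature $(1,q-1)$, and $o_{X_W}$ pushes forward to $o_X$. The claim follows
by the projection formula and induction.

The line bundle $\cV/\cN$ has first Chern class $-\lambda$, so the total Chern classes
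satisfy
\[
 c_\bullet(\cN)\,(1-\lambda)=c_\bullet(\cV).
\]
As $\cV$ is flat, $c$ and $(-\lambda)^q$ are cohomologous. Together with the claim,
this identifies $\varphi(0)(-\lambda)^q$ with the constant term of the modular form
constructed in the proof of Theorem~\ref{thm:A}. We have proved (i).

For (ii), let $p$ be arbitrary and let $t$ have rank $p-1$. Then $Z(t,\varphi)$ is a
combination of pushforwards of the class $c$ from varieties $X_W$ of signature
$(1,q)$. On each of them $c=(-\lambda)^q$, by Lemma~\ref{la:chern} and the last
displayed formula. So $Z(t,\varphi)$ is a multiple of $o_X$. It is zero if $F=\QQ$,
and it equals $\deg Z(t,\varphi)\,o_X$ otherwise, as required.

In signature $(1,q)$ this covers all coefficients in genus $1$, and the series of
higher genus vanish.
\end{proof}

\end{document}
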